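# Well-posedness and freezing for the quenched Edwards–Wilkinson equation with rough disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quenched Edwards–Wilkinson equation on the line, with a Gaussian force that is white in space and has Hölder regularity $H$ in the height. For $H>1/4$ we prove almost sure global existence and uniqueness, and convergence of the mollified equations. This covers the cusped correlators ($H=1/2$) of depinning theory. For $H\le 1/4$ the mollified solutions converge to their initial condition, whatever the driving force. The threshold is therefore exact.

## 1 Introduction

Let $F$ be a centred Gaussian field on $\mathbb R^2$ with $\mathbb E F(x,y)F(x',y')=\delta_0(x-x')\Delta(y-y')$. We study the equation
$$\partial_tu=\partial_x^2u+F(x,u)+f,\qquad u(0)=u_0,\tag{1.1}$$
on the real line, when $\Delta(0)-\Delta(y)$ is of order $|y|^{2H}$ near the origin.

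This is the quenched Edwards–Wilkinson equation, the standard model of an elastic line pushed through a frozen random medium by a constant force $f$; see the review [Wie22]. The case $H=1/2$ is of particular interest. The functional renormalisation group predicts that $\Delta$ develops a linear cusp at depinning [NSTL92, NF93], and exponential correlators are the ones for which the model has been mapped to conserved directed percolation [LDW15]. Yet it is not clear that (1.1) defines an evolution for such $\Delta$. The force is a distribution in $x$, it is evaluated along a curve that depends on the whole medium, and it is not Lipschitz in $u$.

Rigorous work on pinning and depinning is set on a lattice, or among obstacles regular enough for the evolution to be defined by deterministic theory [DDS11, DS12, BT15, DJS20, FI26]. For smooth $\Delta$, (1.1) is a one-dimensional relative of the generalised parabolic Anderson model [GIP15], and a fixed point argument solves it on bounded domains. Gaussian media that are rough in the height have been treated in static minimisation problems [DEP25, OPW25]. For dynamics, the closest result we know is due to Colombo, Hess-Childs and Rowan [CHR26]. They prove uniqueness for ODEs in random fields of Hölder regularity above $1/2$, away from the zeros of the field. Their cancellations come from the motion of the particle, whereas an interface may come to rest.

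We are not aware of an earlier well-posedness result for (1.1) with any $H<1$. Here we decide the question for the whole range of $H$. If $H>1/4$, there is almost surely a unique global solution (Theorem 1.5). If $H\le1/4$, the small scales of the disorder stop the line from moving at all (Theorem 1.6).

**Remark 1.1.** Our proofs use the space variable as the time of an Itô equation, so they are confined to one dimension. The exceptional set in the uniqueness statement may depend on $(u_0,f)$.

### 1.1 Outline of the argument

*Where the exponent comes from.* A line moving at bounded speed feels a bounded total force. On an interval of length $\ell$, such a force bends it by about $\ell^2$. A change of height of this size changes the integral of $F$ over the interval by about $\ell^{1/2+2H}$. This is negligible against the integral of a constant force exactly when $H>1/4$. The computation is a version of the scaling argument of Larkin and Ovchinnikov [LO79].

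*Force-free curves.* The disorder itself bends the line by $\ell^{3/2}$. Comparing the line with its tangents would therefore give errors of order $\ell^{1/2+3H/2}$ and require $H>1/3$. We compare it instead with solutions of $\gamma''+F(x,\gamma)=0$, suitably mollified. Replacing a frozen approximation by the unforced flow in a sewing argument is a technique of Dareiotis, Gerencsér, Lê and Ling [DGLL24].

The curves $\gamma$ are adapted in $x$, so the disorder seen from each of them has its original law. As in Davie's work on path-by-path uniqueness [Dav07], a union bound over a countable family then gives estimates for non-adapted curves. These yield a bound on $\partial_tu$ and a maximum principle.

*Uniqueness from monotonicity.* The maximum principle traps every solution between solutions with slightly larger and slightly smaller data. By the Cameron–Martin theorem, the two bounds have almost the same law. Combining comparison with a change of measure in this way is classical for equations with dynamic noise; see [GP93].

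*Freezing.* For $H\le1/4$ we build stationary supersolutions from left to right. On each short block we may insert a concave kink, and we do so if it increases the final slope. Dondl, Jesenko and Scheutzow use a greedy choice of this kind on the lattice [DJS20]. At $H=1/4$ one scale only withstands a bounded force. We show that the construction can be nested, and that each new scale adds the same amount $c>0$.

### 1.2 Setup and notation

*The disorder.* Let $\Delta(y)=\int\cos(ky)\,\mu(dk)$, where $\mu\neq0$ is a finite symmetric measure. Put $\sigma^2(y)=2(\Delta(0)-\Delta(y))$. Throughout we assume that
$$\sigma(y)\le\Lambda|y|^H\qquad\text{for some }H\in(0,1],\ \Lambda<\infty.$$
For a field $V(x,y)$ and an interval $J=[x,x']$, write $V(J,y)=V(x',y)-V(x,y)$. Let $W$ be the continuous centred Gaussian field with $W(0,\cdot)=0$ and
$$\mathbb E\,W(J,y)W(J',y')=|J\cap J'|\,\Delta(y-y').$$
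Then $F=\partial_xW$.

Fix a smooth probability density $\rho$ supported in $[-1,1]$. For $\varepsilon\in(0,1]$ set $W^\varepsilon(x,y)=\int W(x,y-\varepsilon z)\rho(z)\,dz$. This is a field of the same type. Its function $\sigma_\varepsilon$ satisfies $\sigma_\varepsilon\le\sigma$ and $\sigma_\varepsilon(y)\le C_\varepsilon|y|$, and $\sigma_\varepsilon\to\sigma$ uniformly.

*Integration along a curve.* Let $V$ and all its $y$-derivatives be jointly continuous, and let $v$ be Lipschitz on $J=[x,x']$. Define
$$\int_JV(dz,v(z))=V(J,v(x'))-\int_J\partial_yV([x,z],v(z))\,v'(z)\,dz.\tag{1.2}$$
Summation by parts shows that this is the limit of the sums $\sum_iV([x_i,x_{i+1}],v(x_i))$. In particular it is additive in $J$. Curves with finitely many jumps are treated piece by piece. If $V$ is $C^1$ in $x$, the integral equals $\int_J\partial_xV(z,v(z))\,dz$.

Write $V_\gamma(J,y)=\int_JV(dz,\gamma(z)+y)$ for the field seen from a curve $\gamma$; this is the averaged field of [CG16]. Smoothing $V$ in $x$ shows that (1.2) is invariant under reflection of $x$, and that
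$$\int_JV(dz,\gamma(z)+w(z))=\int_JV_\gamma(dz,w(z)).\tag{1.3}$$

*Forces.* We identify the derivative of a function with its increments over intervals. Thus $v''([x,x'])=v'(x')-v'(x)$, and $g(J)=\int_Jg$ for a function $g$. The random force and the total force on a curve $v$ are
$$F^\varepsilon[v](J)=\int_JW^\varepsilon(dz,v(z)),\qquad A^\varepsilon v=v''+F^\varepsilon[v].$$
For an interval function $D$ put
$$\|D\|_I=|I|^{-1}\sup_{J\subset I}|D(J)|.$$
If $I$ is split into intervals $I_i$, then $\|D\|_I\le\max_i\|D\|_{I_i}$.

A dyadic length is a number $\ell=2^{-n}$ with $n\ge0$, and a dyadic interval has the form $[i\ell,(i+1)\ell]$. We write $P_t=e^{t\partial_x^2}$, $\langle x\rangle=1+|x|$, $\mathbb N=\{1,2,\dots\}$, and $\|\cdot\|_2$ for the norm of $L^2(\Omega)$.

### 1.3 Formulation

Let $u_0$ be bounded and continuous, and let $f\in\mathbb R$. For $\varepsilon\in(0,1]$ and $N\in\mathbb N$, let $u^{\varepsilon,N}$ be the maximal mild solution of
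$$\partial_tu=\partial_x^2u+\mathbf 1_{[-N,N]}\big(F^\varepsilon[u]+f\big),\qquad u(0)=u_0.\tag{1.4}$$
It is constructed in Lemma 2.3. To give a meaning to (1.1), we average the force over boxes of width $\sqrt\varepsilon$ and height $\varepsilon$.

**Definition 1.2.** For $v\in C^1(\mathbb R)$ and $g\in C(\mathbb R)$, we write $A^0v=g$ and $F^0[v]=g-v''$ if, for every $R$,
$$\lim_{\varepsilon\to0}\ \sup\big\{\varepsilon^{-1/2}|(A^\varepsilon v-g)(J)|:\ J\subset[-R,R],\ |J|\le\sqrt\varepsilon\big\}=0.$$
A *solution* of (1.1) is a function $u\in C([0,\infty)\times\mathbb R)$ with $u(0)=u_0$ such that:

1. $\partial_tu$ and $\partial_xu$ exist and are continuous on $(0,\infty)\times\mathbb R$;
2. $\sup_{t\le T}|u(t,x)|=o(|x|)$ as $|x|\to\infty$, for every $T$;
3. $A^0u(t)=\partial_tu(t)-f$ for every $t>0$.

Adding up $O(\varepsilon^{-1/2})$ intervals shows that $F^\varepsilon[v]\to F^0[v]$ as distributions. Hence a solution satisfies (1.1) in the sense of distributions in $x$, with $F(\cdot,u)=\lim_\varepsilon F^\varepsilon[u]$.

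**Assumption 1.3.** $H>1/4$ and $0\in\operatorname{supp}\mu$.

**Assumption 1.4.** $H\le1/4$, and there is $\lambda>0$ such that $\sigma(y)\ge\lambda|y|^H$ for $|y|\le1$.

For example, $\Delta(y)=\exp(-|y|^{2H})$ satisfies one of the two assumptions for every $H\in(0,1]$. The condition on $\operatorname{supp}\mu$ is not needed for existence.

**Theorem 1.5.** *Under Assumption 1.3, fix $u_0$ and $f$. Almost surely, (1.1) has exactly one solution $u$, and $u^{\varepsilon,N}\to u$ locally uniformly on $[0,\infty)\times\mathbb R$ as $(\varepsilon,N)\to(0,\infty)$. Up to null sets, $u$ does not depend on $\rho$. For every $0<\vartheta<2(H\wedge\frac12)-\frac12$, the velocity $\partial_tu$ is locally Hölder continuous on $(0,\infty)\times\mathbb R$, with exponent $\vartheta$ in $x$ and $\vartheta/2$ in $t$.*

**Theorem 1.6.** *Under Assumption 1.4, for all $u_0$, $f$ and $L\in\mathbb N$,*
$$\sup_{N>L}\ \sup_{t\ge0}\ \sup_{|x|\le L}|u^{\varepsilon,N}(t,x)-u_0(x)|\to0\qquad\text{in probability as }\varepsilon\to0.$$
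*The supremum is read as $+\infty$ if one of the $u^{\varepsilon,N}$ blows up.*

The two conclusions exclude each other. If $u\equiv u_0$ were a solution, then $F^\varepsilon[u_0](J)$ would tend to a deterministic number. By Lemma 2.1 below, its limit is a nondegenerate Gaussian variable.

## 2 Preliminaries

### 2.1 The disorder seen from an adapted curve

For deterministic curves, the next lemma is the statistical tilt symmetry of [SVBO88]. Fix $x_0$, and let $\mathcal F_x$ be generated by the fields $W(J,\cdot)$ with $J\subset[x_0,x]$. An *adapted curve* is an $(\mathcal F_x)$-adapted process that is $C^1$ on each piece of a deterministic locally finite partition. It may jump between pieces.

**Lemma 2.1.** *For every adapted curve $\gamma$ there is a continuous adapted field $W_\gamma$ on $[x_0,\infty)\times\mathbb R$ whose increments have the same law as those of $W$. Its increments after $x$ are independent of $\mathcal F_x$. Almost surely, for all $\rho,\varepsilon,J,y$,*
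$$\int W_\gamma(J,y-\varepsilon z)\rho(z)\,dz=\int_JW^\varepsilon(dz,\gamma(z)+y)=:W^\varepsilon_\gamma(J,y).\tag{2.1}$$
*For two adapted curves, $W^\varepsilon_\gamma([x_0,\cdot],0)-W^\varepsilon_{\bar\gamma}([x_0,\cdot],0)$ is a martingale with bracket $\int_{x_0}^\cdot\sigma_\varepsilon^2(\gamma-\bar\gamma)$. For deterministic $\gamma$, the field $W_\gamma$ is defined on all of $\mathbb R^2$ and has the law of $W$.*

*Proof.* Take a partition $\pi=(x_i)$ refining that of $\gamma$, and consider
$$\sum_iW([x_i\wedge x,x_{i+1}\wedge x],\gamma(x_i+)+y).$$
The increments of $W$ in $x$ are independent, and each is stationary in $y$. This sum therefore has the stated law and independence properties.

Let $\gamma_\pi$ be the corresponding step function. The sums for two partitions differ by a variable with second moment $\mathbb E\int_{x_0}^x\sigma^2(\gamma_\pi-\gamma_{\pi'})$. This does not depend on $y$, and it tends to zero with the meshes because $\sigma$ is bounded and continuous. The $L^2$ limit has the law of $W$, so it has a continuous version $W_\gamma$.

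Mollifying the sums gives (2.1) for each fixed kernel. Both sides are continuous in the kernel, so a countable dense family of kernels suffices. The formula for the bracket holds for step functions and passes to the limit. ∎

For $\delta\in(0,1]$ and deterministic values of $\gamma(x_0)$ and $\gamma'(x_0)$, the system
$$d\gamma=\gamma'\,dx,\qquad d\gamma'=-W^\delta(dx,\gamma)\tag{2.2}$$
is an Itô equation with Lipschitz coefficients, since $\sigma_\delta(y)\le C_\delta|y|$. Picard iteration gives a unique global adapted solution [Kun90, Section 3.4]. It is $C^1$. The Itô integral agrees with (1.2), because both are limits of the same Riemann sums. Thus $A^\delta\gamma=0$, and we call $\gamma$ a *force-free curve*.

### 2.2 The approximating equation

**Lemma 2.2.** *Let $r>0$, $x\in\mathbb R$, and let $\ell\le2\sqrt r$ be dyadic. Suppose that $\|D\|_I\le M(1+\operatorname{dist}(x,I))^2$ for all dyadic $I$ of length $\ell$. Then*
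$$|\partial_x^kP_rD(x)|\le C(1+r)\,r^{-k/2}M,\qquad k=0,1,2.$$

*Proof.* At the point $z$, the primitive of $D$ vanishing at $x$ is bounded by $M(|z-x|+2\ell)(1+|z-x|)^2$. Integrate it against the derivative of order $k+1$ of the heat kernel. ∎

The next lemma is a routine fixed point argument, given in the appendix.

**Lemma 2.3.** *Almost surely, for all $\varepsilon,N,u_0,f$, equation (1.4) has a unique maximal mild solution $u$ on an interval $[0,T^*)$, with $u$ and $\sqrt t\,\partial_xu$ bounded on $(0,T]\times\mathbb R$ for each $T<T^*$. The function $t\,\partial_tu$ is also bounded there, and both derivatives are continuous for $t>0$. If $T^*<\infty$, then $u$ is unbounded on $[0,T^*)\times[-N,N]$.*

*With $D(t)=\mathbf 1_{[-N,N]}(F^\varepsilon[u(t)]+f)$, one has $\partial_tu=\partial_x^2u+D$. For $0<\tau\le(t\wedge1)/2$,*
$$\partial_tu(t)=P_\tau\big(\partial_x^2u(t-\tau)+D(t)\big)+\int_{t-\tau}^t\partial_x^2P_{t-s}\big(D(s)-D(t)\big)\,ds.\tag{2.3}$$

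## 3 Force-free curves and pathwise estimates

In Sections 3 and 4 we assume $H>1/4$. Since $\sigma$ is bounded, we may also assume $H\le1/2$. Fix $a<1/2$ and $h<H$ such that
$$\vartheta:=a+2h-1>0.$$
Then $\vartheta<a$. In this section, constants $C$ in pathwise estimates depend only on $a,h,\rho$.

Let $R\in\mathbb N$, let $I\subset[-R,R]$ be dyadic with length $\ell$ and left endpoint $x_I$, and let $\delta\in\ell^2\mathbb N\cap(0,1]$. Denote by $\mathcal G(I,\delta,R)$ the finite set of solutions of (2.2) on $I$ with
$$\gamma(x_I)\in\ell^2\mathbb Z\cap[-R,R],\qquad\gamma'(x_I)\in\ell\,\mathbb Z\cap[-11R/\ell,11R/\ell].$$
Let $\Xi_R\ge1$ be the smallest number such that
$$|W_\gamma(J,y)|\le\Xi_R\ell^a,\qquad|W_\gamma(J,y)-W_\gamma(J,y')|\le\Xi_R\ell^a|y-y'|^h\tag{3.1}$$
for all such $I$ and $\delta$, all $\gamma\in\mathcal G(I,\delta,R)$, all $J\subset I$ and all $y,y'\in[-15R,15R]$.

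**Lemma 3.1.** *Almost surely, $\sup_RR^{-\kappa}\Xi_R<\infty$ for every $\kappa>0$.*

*Proof.* Let $Y=[j,j+2]$ with $j\in\mathbb Z$. By Lemma 2.1 and Brownian scaling, $\ell^{-1/2}\sup_{J\subset I}\|W_\gamma(J,\cdot)\|_{C^h(Y)}$ has the law of $\sup_{J\subset[0,1]}\|W(J,\cdot)\|_{C^h([0,2])}$. This variable has all moments, by Kolmogorov's criterion and Doob's inequality.

For each $\ell$ there are at most $CR^4\ell^{-7}$ relevant choices of $(I,\delta,\gamma,Y)$. Hence, for all large $q$,
$$\mathbb E\,\Xi_R^q\le1+C_qR^4\sum_\ell\ell^{q(1/2-a)-7}\le C_q'R^4.$$
The Borel–Cantelli lemma finishes the proof. ∎

Until the end of Section 4 we fix a realisation for which Lemmas 2.3 and 3.1 hold, and for which (2.1) holds for all the curves above. Let $\ell_R$ be the largest dyadic length with
$$C_0\,\Xi_R\,\ell_R^\vartheta\le1.$$
Here $C_0\ge1$ is a large constant depending only on $a,h,\rho$; the constants $C$ below do not depend on it. On an interval $I$ of length $\ell$ write
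$$[w]=\ell^{-2}\sup_I|w|+\ell^{-1}\sup_I|w'|.$$

**Lemma 3.2.** *Let $I\subset[-R,R]$ be dyadic of length $\ell\le\ell_R$. Let $\varepsilon\in[\ell^2/4,1]$ and $\delta\in\ell^2\mathbb N\cap(0,1]$ satisfy $|\varepsilon-\delta|\le2\ell^2$. Let $v\in C^1(I)$ with $|v|\le R$, and put $Q=\|A^\varepsilon v\|_I$. Then every $\gamma\in\mathcal G(I,\delta,R)$ satisfies*
$$\|F^\varepsilon[v]+\gamma''\|_I\le C\Xi_R\ell^\vartheta(1+[v-\gamma]),\tag{3.2}$$
$$[v-\gamma]\le4\ell^{-2}\sup_I|v-\gamma|+2Q+1,\tag{3.3}$$
*and some $\gamma\in\mathcal G(I,\delta,R)$ satisfies*
$$[v-\gamma]\le10Q+7.\tag{3.4}$$

*Proof.* Since $\gamma''(J)=-W^\delta_\gamma(J,0)$, the slope of $\gamma$ varies by at most $\Xi_R\ell^a\le1$ on $I$. Thus $|\gamma|\le13R$, and $w=v-\gamma$ satisfies $|w|\le14R$. For $J\subset I$ and $|y|\le14R$, (2.1) and (3.1) give
$$|\partial_yW^\varepsilon_\gamma(J,y)|\le C\Xi_R\ell^a\varepsilon^{h-1}\le C\Xi_R\ell^{\vartheta-1},$$
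$$|W_\gamma^\varepsilon(J,0)-W_\gamma^\delta(J,0)|\le\Xi_R\ell^a|\varepsilon-\delta|^h\le C\Xi_R\ell^{1+\vartheta}.$$
By (1.2) and (1.3), for $J=[x,x']$,
$$(F^\varepsilon[v]+\gamma'')(J)=W^\varepsilon_\gamma(J,w(x'))-W^\delta_\gamma(J,0)-\int_J\partial_yW^\varepsilon_\gamma([x,z],w(z))\,w'(z)\,dz.$$
This is at most $C\Xi_R\ell^{1+\vartheta}(1+[w])$ in absolute value, which proves (3.2).

Next, $w''=A^\varepsilon v-(F^\varepsilon[v]+\gamma'')$. If $C_0$ is large, (3.2) therefore implies
$$\ell^{-1}\operatorname{osc}_Iw'\le Q+\tfrac14(1+[w]).\tag{3.5}$$
By the mean value theorem, $\sup|w'|\le2\ell^{-1}\sup|w|+\operatorname{osc}w'$. Hence $[w]\le3\ell^{-2}\sup|w|+Q+\frac14(1+[w])$, and (3.3) follows.

For (3.4), first take the curve $\gamma_0$ with zero initial height and slope. Then $|\gamma_0|\le1$, so (3.3) gives $[v-\gamma_0]\le8R\ell^{-2}+2Q+1$. If $Q\ge R\ell^{-2}$, this proves (3.4).

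Otherwise it shows that $|v'(x_I)|\le11R/\ell$. We can then choose $\gamma$ with $|w(x_I)|\le\ell^2$ and $|w'(x_I)|\le\ell$. For this choice, (3.5) gives
$$[w]\le1+2\ell^{-1}\sup|w'|\le3+2Q+\tfrac12(1+[w]),$$
so $[w]\le4Q+7$. ∎

For $\varepsilon\in[0,1]$ and $K\ge1$, let $\mathcal C^\varepsilon(I,R,K)$ be the set of $v\in C^1(\mathbb R)$ such that, on $I$, one has $|v|\le R$ and $A^\varepsilon v$ is a function bounded by $K$. The following estimates are uniform in $\varepsilon$, include $\varepsilon=0$, and require no adaptedness.

**Proposition 3.3.** *There are numbers $\Theta_R\ge1$, with $\Theta_R=O(R^\kappa)$ for every $\kappa>0$, such that the following holds. If $I\subset[-R,R]$ is dyadic of length $\ell$ and $v,\bar v\in\mathcal C^\varepsilon(I,R,K)$, then*
$$\|F^\varepsilon[v]\|_I\le\Theta_R(\ell^{a-1}+\ell^\vartheta K),\tag{3.6}$$
$$\|F^\varepsilon[v]-F^\varepsilon[\bar v]\|_I\le\Theta_R\ell^\vartheta\big(K+\ell^{-2}\sup_I|v-\bar v|\big).\tag{3.7}$$
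*If moreover $\ell\le\ell_R$, $\varepsilon\le\ell^2$ and $\bar\varepsilon\in[\ell^2/4,\ell^2]$, then*
$$\|F^\varepsilon[v]-F^{\bar\varepsilon}[v]\|_I\le C\Xi_R\ell^\vartheta K.\tag{3.8}$$
*In (3.8), $F^{\bar\varepsilon}$ may be defined with another mollifier, on which $C$ then depends.*

*Proof. Step 1: one scale.* Let $\ell\le\ell_R$, and let $\varepsilon,\bar\varepsilon\in[\ell^2/4,1]$ with $|\varepsilon-\bar\varepsilon|\le\ell^2$. Let $v,\bar v$ be any $C^1$ curves bounded by $R$ on $I$, and put $Q=\|A^\varepsilon v\|_I$ and $\bar Q=\|A^\varepsilon\bar v\|_I$. Take $\delta=\ell^2\lceil\varepsilon/\ell^2\rceil$, and choose $\gamma$ for $v$ as in (3.4). By (3.3),
$$[\bar v-\gamma]\le C\big(1+Q+\bar Q+\ell^{-2}\sup_I|v-\bar v|\big).$$
Apply (3.2), with this $\gamma$, to the pairs $(v,\varepsilon)$, $(\bar v,\varepsilon)$ and $(v,\bar\varepsilon)$. Since $\|\gamma''\|_I\le\Xi_R\ell^{a-1}$, we obtain
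$$\begin{aligned}
\|F^\varepsilon[v]\|_I&\le\Xi_R\ell^{a-1}+C\Xi_R\ell^\vartheta(1+Q),\\
\|F^\varepsilon[v]-F^\varepsilon[\bar v]\|_I&\le C\Xi_R\ell^\vartheta\big(1+Q+\bar Q+\ell^{-2}\sup_I|v-\bar v|\big),\\
\|F^\varepsilon[v]-F^{\bar\varepsilon}[v]\|_I&\le C\Xi_R\ell^\vartheta(1+Q).
\end{aligned}\tag{3.9}$$
If $\bar\varepsilon\le\varepsilon=\ell^2$, the last line allows another mollifier in $F^{\bar\varepsilon}$. Indeed, both mollifications of $W_\gamma(J,\cdot)$ at $0$ then lie within $\Xi_R\ell^{1+\vartheta}$ of $W_\gamma(J,0)$, and the rest of the proof of (3.2) is unchanged.

*Step 2: summation over scales.* Now let $\varepsilon\in[0,1]$, $v\in\mathcal C^\varepsilon(I,R,K)$ and $\ell\le\ell_R$. For dyadic $r\le\ell$ put $\varepsilon_r=\varepsilon\vee r^2$ and
$$d(r)=\max\big\{\|F^\varepsilon[v]-F^{\varepsilon_r}[v]\|_{I'}:\ I'\subset I\text{ dyadic of length }r\big\}.$$
Then $d(r)\to0$ as $r\to0$. This is clear for $\varepsilon>0$, and it is Definition 1.2 for $\varepsilon=0$. In particular $d^*=\sup_rd(r)$ is finite.

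On each $I'$ we have $\|A^{\varepsilon_r}v\|_{I'}\le K+d(r)$. The last line of (3.9), for the pair $(\varepsilon_r,\varepsilon_{r/2})$, gives
$$d(r)\le d(r/2)+C\Xi_Rr^\vartheta(K+d^*).$$
Summing the geometric series yields $d^*\le C\Xi_R\ell^\vartheta(K+d^*)$. If $C_0$ is large, it follows that
$$d(\ell)\le C\Xi_R\ell^\vartheta K\le K.$$
Now use (3.9) with $\varepsilon_\ell$ in place of $\varepsilon$ and with $Q,\bar Q\le2K$. This proves (3.8). It also proves (3.6) and (3.7) for $\ell\le\ell_R$, with constant $C\Xi_R$.

For $\ell>\ell_R$, split $I$ into intervals of length $\ell_R$. Then (3.6) and (3.7) hold with $\Theta_R=C\Xi_R\ell_R^{-2}$. This is bounded by a constant times a power of $\Xi_R$, so Lemma 3.1 applies. ∎

**Corollary 3.4 (maximum principle).** *Suppose that $A^0v$ and $A^0\bar v$ exist, that $v\le\bar v$, and that $v(x_0)=\bar v(x_0)$. Then $A^0v(x_0)\le A^0\bar v(x_0)$.*

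*Proof.* Put $w=\bar v-v$ and $g=A^0\bar v-A^0v$. Then $w(x_0)=w'(x_0)=0$ and
$$w''=g-(F^0[\bar v]-F^0[v]).$$
Let $\tilde I$ be a union of two adjacent dyadic intervals of length $\ell$ that contains $[x_0,x_0+\ell]$. Put $s=\sup_{\tilde I}|w'|$, so that $\sup_{\tilde I}|w|\le2\ell s$. By (3.7), with $R$ and $K$ independent of $\ell$,
$$s\le4K\ell+2\Theta_R\ell^{1+\vartheta}(K+2s/\ell).$$
Hence $s=O(\ell)$ as $\ell\to0$. Using (3.7) again, we get $w'(x)=g(x_0)(x-x_0)+o(\ell)$ uniformly on $\tilde I$. Therefore
$$0\le w(x_0+\ell)=\tfrac12g(x_0)\ell^2+o(\ell^2),$$
and $g(x_0)\ge0$. ∎

## 4 A priori bounds and existence

Fix $u_0$, $f$ and $T\ge1$. In this section, $C'$ denotes constants that may depend on the realisation, on $T$ and on $f$, but not on $\varepsilon$, $N$ or the number $S$ below.

**Lemma 4.1.** *Let $S\ge1+|f|$ and put $S_x=S\langle x\rangle^{1/2}$. Suppose that $u=u^{\varepsilon,N}$ satisfies $|u(t,x)|\le S_x$ on $[0,T']\times\mathbb R$, where $T'\le T$ and $T'<T^*$. Then, for $0<t\le T'$,*
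$$|\partial_tu(t,x)|\le C't^{-1}S_x^{1+\vartheta/6},\tag{4.1}$$
$$|u(t,x)-P_tu_0(x)|\le C't^{\vartheta/2}S_x^{1-\vartheta/4}.\tag{4.2}$$

*Proof.* A dyadic interval $I$ either lies in $[-N,N]$, where $A^\varepsilon u=\partial_tu-f$, or $D$ vanishes on it. In the first case we use Proposition 3.3 with $R=\lceil S\max_{z\in I}\langle z\rangle\rceil$. By the growth bound on $\Theta_R$, for every $x$ we have
$$\Theta_R\le\Theta(x)\big(1+\operatorname{dist}(x,I)\big),\qquad\text{where }\Theta(x):=C'S_x^{\vartheta^2/12}\ge1.$$

*Step 1: the velocity.* Put $\tau(x)=(C_1\Theta(x))^{-2/\vartheta}$, with $C_1\ge1$ to be chosen, and
$$m=1+\sup_{0<t\le T',\ x\in\mathbb R}(t\wedge\tau(x))\,|\partial_tu(t,x)|/S_x.$$
This is finite by Lemma 2.3. Fix $(t,x)$, and set $\tau=(t\wedge\tau(x))/2$ and $K=mS_x/\tau$. Since $S_z\le S_x(1+|z-x|)^{1/2}$,
$$|\partial_tu(s,z)|+|f|\le K(1+|z-x|)\qquad\text{for }s\in[t-\tau,t],\ z\in\mathbb R.$$
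In particular $|u(t,z)-u(s,z)|\le K(t-s)(1+|z-x|)$. Apply (3.7) at the dyadic length $\ell\in[\sqrt{t-s},2\sqrt{t-s})$, and then Lemma 2.2. This gives
$$|\partial_x^kP_{t-s}(D(s)-D(t))(x)|\le C\Theta(x)K(t-s)^{(\vartheta-k)/2},\qquad k=0,2.\tag{4.3}$$
In the same way, (3.6) gives
$$|P_\tau D(t)(x)|\le C\Theta(x)\big(\tau^{(a-1)/2}+\tau^{\vartheta/2}K\big)+|f|.$$
Finally, $|\partial_x^2P_\tau u(t-\tau)(x)|\le CS_x/\tau$. Insert these three bounds in (2.3) and use $\Theta(x)\tau^{\vartheta/2}\le1/C_1$. We obtain
$$\tau|\partial_tu(t,x)|\le CS_x+CC_1^{-1}mS_x,$$
with $C$ independent of $C_1$. Taking the supremum, and then $C_1$ large, gives $m\le C$. Since $1/\tau(x)=C'S_x^{\vartheta/6}$, this proves (4.1).

*Step 2: the height.* Fix $x$ and $0<s<t$. By (4.1), the bound $|\partial_tu(s,z)|+|f|\le K(1+|z-x|)$ holds with $K=C's^{-1}S_x^{1+\vartheta/6}\ge1$. Let $\ell$ be the largest dyadic length not exceeding $\sqrt{t-s}\wedge K^{-1/2}$. By (3.6) and Lemma 2.2,
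$$|P_{t-s}D(s)(x)|\le C'\Theta(x)(\ell^{a-1}+\ell^\vartheta K)\le C'\Theta(x)\big((t-s)^{-1/2}+K^{1-\vartheta/2}\big).$$
Integrate over $s\in(0,t)$. Since $\vartheta^2/12+(1+\vartheta/6)(1-\vartheta/2)\le1-\vartheta/4$, we obtain (4.2). ∎

**Proposition 4.2.** *All the $u^{\varepsilon,N}$ are global. For every $T$ there is $S$ such that $|u^{\varepsilon,N}(t,x)|\le S\langle x\rangle^{1/2}$ for all $t\le T$ and all $x,\varepsilon,N$. The family is relatively compact for locally uniform convergence. Every limit point as $(\varepsilon,N)\to(0,\infty)$ is a solution of (1.1), whichever mollifier is used in Definition 1.2. For $t>0$, its velocity is locally $\vartheta$-Hölder in $x$ and $\vartheta/2$-Hölder in $t$.*

*Proof.* Choose $S\ge1+|f|$ so large that $\|u_0\|_\infty+C'T^{\vartheta/2}S^{1-\vartheta/4}\le S/2$. By (4.2), as long as $|u^{\varepsilon,N}|\le S_x$, we in fact have $|u^{\varepsilon,N}|\le S_x/2$. The function $t\mapsto\sup_x|u^{\varepsilon,N}(t,x)|/S_x$ is continuous, so the bound holds up to time $T\wedge T^*$. Lemma 2.3 then excludes blow-up.

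Fix $t_0\in(0,1)$. In the rest of the proof, constants may depend on the realisation, the data, $t_0$ and $T$, but not on $\varepsilon$ or $N$. Write $V=\partial_tu^{\varepsilon,N}$. By (2.3),
$$V(t)-P_\tau V(t-\tau)=P_\tau\big(D(t)-D(t-\tau)\big)+\int_{t-\tau}^t\partial_x^2P_{t-s}\big(D(s)-D(t)\big)\,ds.$$
For $t\in[t_0,T]$ and $\tau\le t_0/2$, estimate (4.3) holds with $K$ given by (4.1). Hence
$$|V(t,x)|\le C\langle x\rangle,\qquad|V(t,x)-P_\tau V(t-\tau)(x)|\le C\tau^{\vartheta/2}\langle x\rangle.\tag{4.4}$$

For $t\ge2t_0$ and $j\ge1$, put $\tau_j=2^{-j}t_0$ and $V_j=P_{\tau_j}V(t-\tau_j)$. Then $V_j\to V(t)$, and
$$V_{j+1}-V_j=P_{\tau_{j+1}}\big(V(t-\tau_{j+1})-P_{\tau_{j+1}}V(t-\tau_j)\big).$$
By (4.4), this difference is $O(\tau_j^{\vartheta/2}\langle x\rangle)$ and its $x$-derivative is $O(\tau_j^{(\vartheta-1)/2}\langle x\rangle)$. Summing over $j$ shows that $V(t)$ is $\vartheta$-Hölder, with a constant of at most linear growth. Then (4.4) shows that $V$ is locally $\vartheta/2$-Hölder in time.

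Since $\partial_x^2u^{\varepsilon,N}=V-D$, estimate (3.6) bounds $u^{\varepsilon,N}(t)$ in $C^{1+a}_{\mathrm{loc}}$, uniformly for $t\in[t_0,T]$. Estimate (4.2) gives equicontinuity at $t=0$. By the Arzelà–Ascoli theorem the family is relatively compact. Along a convergent sequence, the derivatives $\partial_t$ and $\partial_x$ converge locally uniformly for $t>0$.

Let $u$ be a limit point, and fix $t>0$ and a compact set of values of $x$. For all small dyadic $\ell$, all dyadic $I$ of length $\ell$ meeting this set, and all $\bar\varepsilon\in[\ell^2/4,\ell^2]$, estimate (3.8) gives
$$\|\partial_tu^{\varepsilon,N}(t)-f-A^{\bar\varepsilon}u^{\varepsilon,N}(t)\|_I\le C\ell^\vartheta$$
once $\varepsilon\le\ell^2$ and $N$ is large. By (1.2), $A^{\bar\varepsilon}$ is continuous under $C^1$ convergence, so the same bound holds for $u$. An interval of length at most $\sqrt{\bar\varepsilon}$ is covered by two such $I$, and $\ell\le2\sqrt{\bar\varepsilon}$. Hence $A^0u(t)=\partial_tu(t)-f$. By the last sentence of Proposition 3.3, this holds for every mollifier. ∎

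## 5 Stationary barriers for $H\le1/4$

Assumption 1.4 holds in this section, and constants depend only on $H,\lambda,\Lambda$ and $\Delta(0)$.

Fix $\varepsilon>0$ and $G\ge0$. A *$G$-barrier*, on an interval with left endpoint $0$, is a continuous, piecewise $C^1$ curve $v$ with $v(0)=0$ and $v'(0+)\le0$ such that
$$x\mapsto v'(x+)+F^\varepsilon[v]([0,x])+Gx\quad\text{is non-increasing.}$$
In other words $A^\varepsilon v+G\le0$, and concave kinks are allowed. For an adapted curve $\gamma$ put $M_\gamma(x)=-W^\varepsilon_\gamma([0,x],0)$. By Lemma 2.1, this is a Brownian motion with variance at most $\Delta(0)$ per unit length.

We will use *tilting* by a deterministic smooth function $\varphi$: we apply a construction to the field $W^\varepsilon_\varphi$, which has the law of $W^\varepsilon$, and add $\varphi$ to the resulting curves. By (1.3), this adds $\varphi''$ to the total force.

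**Proposition 5.1.** *For every $G\ge0$ and every dyadic $\eta$, the following holds for all sufficiently small $\varepsilon$. There are a $G$-barrier $v$ on $[0,\infty)$ and a curve $\gamma$ adapted to $W^\varepsilon$ such that, for every $L\in\eta\mathbb N$, the restriction $v|_{[0,L]}$ is a measurable function of $W^\varepsilon|_{[0,L]\times\mathbb R}$, and*
$$\Big\|\sup_{[0,L)}|v'-M_\gamma|\Big\|_2+\Big\|\sup_{[0,L)}|v-\gamma|\Big\|_2\le\eta\sqrt L.\tag{5.1}$$

*Proof.* For $G=0$, take $v=\gamma$ to be the force-free curve with $\delta=\varepsilon$ and zero initial data. Let $c$ and $\theta$ be the constants of Lemma A.1. We show that the statement for $G$ implies the statement for $G+c$. This suffices, since $c$ does not depend on $G$ and a $G$-barrier is also a barrier for every smaller force.

*Step 1: gaining slope on one block.* Let $\ell\le1/2$ be dyadic, and put $p=\ell^{(1+2H)/(2-2H)}$. Then
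$$p^2=\ell(p\ell)^{2H},\qquad\ell\le p\le\ell^{(1+3H)/2}.\tag{5.2}$$
The inequality $p\ge\ell$ is where we use $H\le1/4$.

Take $\eta\le\min(\ell^{3/2},cp/3)$, to be decreased below. Let $(v_0,\gamma_0)$ be given by the statement for $G$, and let $(v_1,\gamma_1)$ be its tilt by $\varphi(x)=-px$. Both $v_0$ and $v_1$ are $G$-barriers. Define
$$X_s=1+p^{-1}(M_{\gamma_0}-M_{\gamma_1})(\ell s),\qquad Z_s=\int_0^sX_r\,dr,\qquad s\in[0,1].$$
By (5.1),
$$\Big\|\sup_{s<1}|(v_0'-v_1')(\ell s)-pX_s|\Big\|_2\le2\eta,\qquad\Big\|\sup_{s<1}|(\gamma_0-\gamma_1)(\ell s)-p\ell Z_s|\Big\|_2\le4\eta.$$
The process $X$ is a continuous martingale, with
$$\langle X\rangle_s=\ell p^{-2}\int_0^s\sigma_\varepsilon^2\big((\gamma_0-\gamma_1)(\ell r)\big)\,dr.$$

Put $q(z)=\ell p^{-2}\sigma^2(p\ell z)$. By (5.2), $\lambda^2|z|^{2H}\le q(z)\le\Lambda^2|z|^{2H}$ for $|z|\le2$. The function $\sigma^2$ is uniformly continuous, and $\sigma_\varepsilon^2\to\sigma^2$ uniformly. For fixed $\ell$ we may therefore take first $\eta$ and then $\varepsilon$ so small that
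$$\mathbb P\Big(\sup_{s\le1}\Big|\langle X\rangle_s-\int_0^sq(Z_r)\,dr\Big|>\theta\Big)\le c.$$
Lemma A.1 then gives $\mathbb EX_1^-\ge2c$.

On $[0,\ell]$, let $\tilde v$ be whichever of $v_0$ and $v_1$ has the larger slope at $\ell-$, with ties resolved in favour of $v_0$. It is a $G$-barrier that depends only on the disorder over $[0,\ell]$. Moreover,
$$\mathbb E\tilde v'(\ell-)=\mathbb Ev_0'(\ell-)+\mathbb E\big(v_0'(\ell-)-v_1'(\ell-)\big)^-\ge2cp-3\eta\ge c\ell.\tag{5.3}$$

We also need to bound the fluctuations of $\tilde v'$. By (5.1) and (5.2), $\|\sup_{[0,\ell)}|\gamma_i|\|_2\le C\ell^{3/2}$ for $i=0,1$. The martingale $M_{\gamma_i}+W^\varepsilon(\cdot,0)$ has bracket $\int\sigma_\varepsilon^2(\gamma_i)$. By Doob's inequality, its supremum over $[0,\ell]$ has $L^2$ norm at most $C\ell^{(1+3H)/2}$. Adding the bounds for the two candidates gives
$$\Big\|\sup_{[0,\ell)}|\tilde v'+W^\varepsilon(\cdot,0)|\Big\|_2\le C\ell^{(1+3H)/2}.\tag{5.4}$$

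*Step 2: exchanging slope for force.* Let $\hat v$ be the tilt of $\tilde v$ by $\varphi(x)=-cx^2/2$. It is a $(G+c)$-barrier on $[0,\ell]$. Put $e=\hat v'+W^\varepsilon(\cdot,0)$. Then
$$b:=\mathbb E\,e(\ell-)\ge0,\qquad\Big\|\sup_{[0,\ell)}|e|\Big\|_2\le C\ell^{(1+3H)/2}.\tag{5.5}$$
The first bound follows from (5.3). The second follows from (5.4), because the tilt adds errors of size $c\ell$ and $C\ell^{1/2+2H}$.

*Step 3: concatenation.* Put $x_k=k\ell$ and $y_0=p_0=0$. Given $(y_k,p_k)$, define on $[x_k,x_{k+1})$
$$\gamma(x)=y_k+p_k(x-x_k),\qquad v(x)=\gamma(x)+\hat v_k(x-x_k).$$
Here $\hat v_k$ is the curve of Step 2, built from the field $W^\varepsilon_\gamma$ on this block. Continue with
$$y_{k+1}=v(x_{k+1}-),\qquad p_{k+1}=v'(x_{k+1}-)-b.$$
Since $b\ge0$, the kinks at the points $x_k$ are concave. By (1.3), $v$ is a $(G+c)$-barrier. The curve $\gamma$ is adapted, and $v|_{[0,x_k]}$ depends only on the disorder over $[0,x_k]$.

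By Lemma 2.1, the fields used on the different blocks are independent copies of $W^\varepsilon$ over $[0,\ell]$. The corresponding errors $e_k$ are thus independent copies of $e$. On the $k$-th block,
$$v'(x)-M_\gamma(x)=\sum_{j<k}\big(e_j(\ell-)-b\big)+e_k(x-x_k),\qquad|v-\gamma|\le\ell\sup|\hat v_k'|.$$
The sum is a martingale in $k$, to which we apply Doob's inequality. For the other two terms, we bound the maximum over blocks by the square root of the sum of squares. By (5.5), for $L=n\ell$ the left-hand side of (5.1) is at most
$$C\sqrt n\,\ell^{(1+3H)/2}+C\sqrt n\,\ell^{3/2}\le C\ell^{3H/2}\sqrt L.$$
Given a dyadic tolerance $\eta'$, choose $\ell\le\eta'$ with $C\ell^{3H/2}\le\eta'$. This proves the statement for $G+c$. ∎

## 6 Proof of the main results

*Proof of Theorem 1.5.* By Proposition 4.2, and since $a$ and $h$ can be taken arbitrarily close to $1/2$ and $H\wedge\frac12$, all the assertions follow once uniqueness is proved. Solutions are continuous, so it is enough to show that they almost surely agree at a fixed point $(T,x_*)$.

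Let $U(W)=\limsup_nu^{1/n,n}(T,x_*)$, viewed as a measurable function of the field. Let $E_S$ be the set of fields for which $|u^{1/n,n}(t,x)|\le S\langle x\rangle^{1/2}$ for all $n$, all $t\le T$ and all $x$. By Proposition 4.2, $\mathbb P(W\in E_S)\to1$ as $S\to\infty$. Fix $S$.

*Step 1: a Cameron–Martin shift.* Take a smooth function $\varphi\ge1$ with $\varphi(x)=|x|$ for $|x|\ge2$. For $j\ge0$ put
$$\chi_j(x)=\big(1-\big||x|-j\big|\big)^+,\qquad k_j=\frac1{S(j+2)},\qquad\psi_j(y)=\int_{|k|\le k_j}\cos(ky)\,\mu(dk).$$
Since $0\in\operatorname{supp}\mu$, we have $\psi_j(y)\ge\cos(1)\,\mu([-k_j,k_j])>0$ for $|y|\le S(j+2)$. Choose summable numbers $c_j>0$, with $c_0,c_1,c_2$ large, and set $\psi(x,y)=\sum_jc_j\chi_j(x)\psi_j(y)$. Then
$$\psi(x,y)>\varphi''(x)\qquad\text{whenever }|y|\le S\langle x\rangle^{1/2}.\tag{6.1}$$

The function $\Psi(x,y)=\int_0^x\psi(z,y)\,dz$ belongs to the Cameron–Martin space of $W$. To see this, let $\beta_j$ be the Brownian motion obtained from $W(\cdot,0)$ by keeping only the height frequencies $|k|\le k_j$. The series $\zeta=\sum_jc_j\int\chi_j\,d\beta_j$ converges in $L^2$, and $\Psi(x,y)=\mathbb E[W(x,y)\zeta]$.

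For $\eta\ne0$ put
$$W^{(\eta)}=W_{\eta\varphi}+\eta\Psi.$$
By Lemma 2.1 and the Cameron–Martin theorem, the law of $W^{(\eta)}$ is equivalent to that of $W$, and it converges to that law in total variation as $\eta\to0$. In particular, Proposition 4.2 almost surely applies to $W^{(\eta)}$.

*Step 2: comparison.* Let $\eta>0$ and suppose that $W^{(\eta)}\in E_S$. For the field $W^{(\eta)}$, choose a limit point $\tilde u$ of the $u^{1/n,n}$ with $\tilde u(T,x_*)=U(W^{(\eta)})$. Put $\bar u=\tilde u+\eta\varphi$. By (1.3), (2.1) and the continuity of $\psi$, the force $A^0\bar u(t)$ exists for the original field $W$. By (6.1),
$$\partial_t\bar u-A^0\bar u=f+\eta\big(\psi(x,\tilde u)-\varphi''\big)>f\qquad\text{on }(0,T]\times\mathbb R.\tag{6.2}$$

Let $u$ be any solution of (1.1). Then $\bar u>u$ at time $0$. Since $u$ and $\tilde u$ grow sublinearly, $\bar u>u$ also holds for large $|x|$, uniformly in $t\le T$. If the inequality failed somewhere, there would be a first contact point $(t_1,x_1)$ with $t_1>0$. At that point $\partial_t\bar u\le\partial_tu$, and $A^0\bar u\ge A^0u$ by Corollary 3.4. This contradicts (6.2).

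Hence $u(T,x_*)\le U_\eta$, where $U_\eta:=U(W^{(\eta)})+\eta\varphi(x_*)$. In the same way, $u(T,x_*)\ge U_{-\eta}$ if $W^{(-\eta)}\in E_S$.

*Step 3: conclusion.* By Step 2, the oscillation of $\arctan u(T,x_*)$ over all solutions $u$ is almost surely bounded by the random variable
$$\arctan U_\eta-\arctan U_{-\eta}+2\pi\mathbf 1_{\{W^{(\eta)}\notin E_S\}}+2\pi\mathbf 1_{\{W^{(-\eta)}\notin E_S\}}.$$
As $\eta\to0$, its expectation tends to $4\pi\,\mathbb P(W\notin E_S)$. This is arbitrarily small for large $S$. The oscillation therefore vanishes almost surely. ∎

*Proof of Theorem 1.6.* Fix $\eta>0$. Let $r$ be a small dyadic length and put $m=\eta r^{-2}$. Since $u_0$ is bounded and continuous, for all sufficiently small $r$ we have $m>2\|u_0\|_\infty$ and
$$|u_0(x)-u_0(x_0)|\le\eta+m(x-x_0)^2\qquad\text{for }x\in\mathbb R,\ |x_0|\le L.\tag{6.3}$$

*Step 1: barriers near $u_0$.* Take $G>|f|+4m$. For $x_0\in r\mathbb Z\cap[-L,L]$ put
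$$\varphi(x)=u_0(x_0)+3\eta+2m(x-x_0)^2.$$
For small $\varepsilon$, apply Proposition 5.1, with tolerance $r$, to the field $W^\varepsilon_\varphi$ to the right of $x_0$ and to its reflection to the left of $x_0$. The two barriers form a curve $w$ on $\mathbb R$ with $w(x_0)=0$, and any kink at $x_0$ is concave. The curve $v=\varphi+w$ satisfies
$$A^\varepsilon v+G-4m\le0.\tag{6.4}$$

By (5.1), $\|\sup_{|x-x_0|<2^jr}|w'|\|_2^2\le C2^jr$ for $j\ge0$, with $C$ independent of $G$. Apply Chebyshev's inequality at level $m2^{j-1}r$ and sum over $j$. Outside an event of probability $C/(m^2r)=Cr^3/\eta^2$, we get
$$|w'(x)|\le m\,(r\vee|x-x_0|)\qquad\text{for all }x.$$
With probability at least $1-CLr^2/\eta^2$, this holds for all the points $x_0$ at once. On that event,
$$u_0(x_0)+2\eta+m(x-x_0)^2\le v(x)\le u_0(x_0)+4\eta+3m(x-x_0)^2.$$
By (6.3), $v>u_0$ everywhere, and $v(x)\le u_0(x)+9\eta$ for $|x-x_0|\le r$.

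Let $N>L$. Then $v(\pm N)>\sup u_0$, and the outward slopes $s_+=v'(N-)$ and $s_-=-v'(-N+)$ are positive. For $\pm x>N$, redefine
$$v(x)=v(\pm N)+s_\pm\log(1+|x|-N).$$
The new curve still lies above $u_0$. It tends to infinity as $|x|\to\infty$, and $v''<0$ outside $[-N,N]$.

*Step 2: comparison.* We claim that $u=u^{\varepsilon,N}$ stays below $v$. Otherwise there is a first contact point $(t_1,x_1)$, and $\partial_tu(t_1,x_1)\ge0$. The function $z=v-u(t_1)$ is nonnegative, vanishes at $x_1$ and has only concave kinks. Hence $z'(x_1+)\le z'(x_1-)\le0$.

Let $J=[x_1,x]$ with $x\downarrow x_1$. The two curves are locally Lipschitz and agree at $x_1$, and $\partial_yW^\varepsilon(J,\cdot)\to0$ locally uniformly. So (1.2) gives
$$F^\varepsilon[v](J)-F^\varepsilon[u(t_1)](J)=o(|J|).$$
If $x_1\in[-N,N)$, then (6.4) and (1.4) yield
$$z'(x)-z'(x_1+)\le-(G-4m-f)|J|+o(|J|).$$
For the other values of $x_1$ we have $z'(x)-z'(x_1+)\le v''(x_1+)|J|+o(|J|)$, with $v''(x_1+)<0$. In both cases $z'<0$ immediately to the right of $x_1$. This contradicts $z\ge0$.

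Thus, with probability at least $1-CLr^2/\eta^2$, we have $u^{\varepsilon,N}\le u_0+9\eta$ on $[0,T^*)\times[-L,L]$ for all $N>L$. For the lower bound, apply the same argument to $-u$. It solves (1.4) with force $-f$, the reflected mollifier, and the field $-W(x,-y)$, which has the law of $W$. The upper and lower barriers bound $u$ on $[-N,N]$, so $T^*=\infty$ by Lemma 2.3. Let $\varepsilon\to0$ and then $r\to0$. Since $\eta$ was arbitrary, the theorem follows. ∎

## Appendix A Auxiliary lemmas

**Lemma A.1.** *Given $H\in(0,1/2]$ and $0<\lambda\le\Lambda$, there are $c,\theta>0$ with the following property. Let $X$ be a continuous martingale on $[0,1]$ with $X_0=1$, and put $Z_s=\int_0^sX_r\,dr$. Let $q\ge0$ be continuous, with $\lambda^2|z|^{2H}\le q(z)\le\Lambda^2|z|^{2H}$ for $|z|\le2$. If*
$$\sup_{s\le1}\Big|\langle X\rangle_s-\int_0^sq(Z_r)\,dr\Big|\le\theta\tag{A.1}$$
*holds with probability at least $1-c$, then $\mathbb EX_1^-\ge2c$.*

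*Proof.* Set
$$r_1=\frac{\lambda^2}2\int_0^{1/2}(s/2)^{2H}\,ds,\qquad s_*=\frac{r_1}{4\Lambda^2},\qquad r_2=\frac{\lambda^2}2\Big(\frac{s_*}4\Big)^{1+2H},\qquad\theta=\frac{r_1\wedge r_2}2.$$
By the Dambis–Dubins–Schwarz theorem, $X=1+B_{\langle X\rangle}$ for a Brownian motion $B$ on an extended probability space. Let $E$ be the event that
$$|B|\le\tfrac12\text{ on }[0,r_1],\qquad B\le1\text{ on }[0,r_1+r_2],\qquad B_{r_1+r_2}\le-2.$$
Define $c=\mathbb P(E)/3>0$.

We claim that $X$ reaches $-1$ whenever $E$ and (A.1) both hold. Suppose it does not. Then $\langle X\rangle_1<r_1+r_2$, so $-1<X\le2$ and $|Z|\le2$ on $[0,1]$.

As long as $\langle X\rangle_s\le r_1$, we have $X_s\ge1/2$ and $Z_s\ge s/2$. By (A.1) and the choice of $r_1$, the bracket reaches $r_1$ at some time $s_1\le1/2$. Also $r_1/2\le\int_0^{s_1}q(Z_r)\,dr\le2\Lambda^2s_1$, so $s_1\ge s_*$.

Since $Z_{s_1}\ge s_*/2$ and $X>-1$, we have $Z\ge s_*/4$ on $[s_1,s_1+s_*/4]\subset[0,1]$. Consequently
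$$\langle X\rangle_1\ge r_1+2r_2-2\theta\ge r_1+r_2,$$
which is a contradiction. Hence $\mathbb P(\sup X^-\ge1)\ge2c$. Doob's inequality for the submartingale $X^-$ finishes the proof. ∎

*Proof of Lemma 2.3.* Here constants may depend on the realisation, on $\varepsilon,N,f,T$, and on bounds for the functions involved. The field $W^\varepsilon$ and its first two $y$-derivatives are $1/3$-Hölder in $x$, locally uniformly. For $I\subset[-N,N]$ of length $\ell\le1$, formula (1.2) therefore gives
$$\begin{aligned}
\|F^\varepsilon[v]\|_I&\le C\ell^{-2/3}(1+\ell\|v'\|_\infty),\\
\|F^\varepsilon[v]-F^\varepsilon[\bar v]\|_I&\le C\ell^{-2/3}\big((1+\ell\|v'\|_\infty)\|v-\bar v\|_\infty+\ell\|v'-\bar v'\|_\infty\big).
\end{aligned}\tag{A.2}$$
Use Lemma 2.2 with $\ell$ comparable to $\sqrt{t-s}$, and note that
$$\int_0^t(t-s)^{-1/3}\Big(1+\sqrt{\tfrac{t-s}s}\Big)\Big(1+\sqrt{\tfrac t{t-s}}\Big)\,ds=Ct^{2/3}.$$
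It follows that the map $u\mapsto P_tu_0+\int_0^tP_{t-s}D(s)\,ds$ is a contraction on a ball for the norm
$$\sup_{0<t\le T}\big(\|u(t)\|_\infty+\sqrt t\,\|\partial_xu(t)\|_\infty\big),$$
on the space of continuous functions whose $x$-derivative is continuous for $t>0$. The time $T$ depends on $u_0$ only through $\|u_0\|_\infty$.

This gives a maximal solution, which can only end if its supremum norm is unbounded. Outside $[-N,N]$ it solves the heat equation, so the maximum principle gives the stated blow-up criterion.

Let $t\le T<T^*$ and $t-\tau\le s<t$. The mild formulation gives $\|u(t)-u(s)\|_\infty\le C\sqrt{(t-s)/t}$. By (A.2) and Lemma 2.2,
$$\|\partial_x^2P_{t-s}(D(s)-D(t))\|_\infty\le Ct^{-1/2}(t-s)^{-5/6}.$$
The right-hand side of (2.3), which we call $V(t)$, is therefore well defined. For fixed $\tau$ it is continuous in $(t,x)$, and for $\tau=(t\wedge1)/2$ it is bounded by $C/t$.

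For $r>0$, the function $P_ru$ is $C^1$ in time and satisfies $\partial_tP_ru=\partial_x^2P_ru+P_rD$. Insert the mild formulation started at time $t-\tau$, and use
$$\int_{t-\tau}^t\partial_x^2P_{r+t-s}D(t)\,ds=(P_{r+\tau}-P_r)D(t).$$
This gives $\partial_tP_ru=P_rV$. Letting $r\to0$ proves (2.3) and the identity $\partial_tu=\partial_x^2u+D$. ∎
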